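\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[most]{tcolorbox}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\newtheorem{definition}[lemma]{Definition}
\newtcolorbox{graybox}{colback=black!5,colframe=black,arc=0pt,boxrule=1pt}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\dmon}{d_{\mathsf{mon}}}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{Streaming Convex Constraints in $\Ot(\sqrt d)$ Passes,\\ and the Exact Distance to Monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

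\begin{abstract}
Suppose that $m$ arbitrary convex functions on a $d$-dimensional convex body arrive in a stream. We show that their maximum can be minimized to inverse-polynomial accuracy in $\Ot(\sqrt d)$ passes, while storing only $\Ot(d)$ of the functions over the entire run. No linearity, smoothness or barrier is assumed. To our knowledge, earlier algorithms of this generality need a number of passes linear in $d$.

We apply this to the distance to monotonicity of a function on a streamed $n$-vertex DAG. For functions with $k$ values, we compute the distance exactly in $\Ot(\sqrt{nk})$ passes, with $\Ot(nk)$ space and $\Ot(nk)$ total communication. We prove that this communication is optimal up to logarithmic factors. With $\Ot(n)$ space, the exact Boolean distance and every $L_p$ distance take $\Ot(\sqrt n)$ passes, whereas the exact Hamming distance of a real-valued function requires $\widetilde\Omega(n)$ passes.

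The algorithm follows a path of inscribed ellipsoids, from which each constraint demands a random margin. Our space bounds count the memory kept between stream items; local computation is unrestricted.
\end{abstract}

\section{Introduction}

Let $G=(V,\vec E)$ be an $n$-vertex DAG. A function $f:V\to\R$ is \emph{monotone} if no edge $(u,v)$ has $f(u)>f(v)$. Its \emph{distance to monotonicity} $\dmon(f)$ is the least Hamming distance from $f$ to a monotone function.

Azarmehr, Behnezhad, Chung, Ghafari, Lange and Rubinfeld \cite{ABC} introduced this problem for edge streams with $\Ot(n)$ space.\footnote{$\Ot$ and $\widetilde\Omega$ hide factors polylogarithmic in the input size and in $1/\eps$.} For Boolean $f$, they gave a $(1+\eps)$-approximation in $n^{1/2+o(1)}\mathrm{poly}(1/\eps)$ passes. Hoppenworth, Li, Mahabadi and Tarnawski \cite{HLMT} lowered the exponent to $1/3$ by speeding up reachability. The dependence on $1/\eps$ keeps both results far from an exact answer. The exact problem contains bipartite matching, for which \cite{HLMT} needs $n^{2/3+o(1)}$ passes.

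We show that convexity alone suffices for a square-root bound. Let $\cX\subset\R^d$ be a known convex body and let $h_1,\dots,h_m:\cX\to[0,1]$ be continuous convex functions, with $m\ge2$. For $H\subseteq[m]$, write $\opt(H)=\min_{y\in\cX}\max_{i\in H}h_i(y)$, with $\opt(\emptyset)=0$.

\begin{graybox}
\begin{theorem}\label{thm:main}
For every $\eps\in(0,1/2)$, there is a randomized algorithm that makes $O(\sqrt d\,\log m\,\log(d/\eps))$ passes over $h_1,\dots,h_m$ and outputs $y\in\cX$ and $H\subseteq[m]$ with
\[
\max_{i\in[m]}h_i(y)\le\opt(H)+\eps .
\]
The only functions it ever stores are those in $H$, and $\mathbb E|H|=O\big(d\log^2m\,\log^4\frac{d\log m}{\eps}\big)$. Apart from these, it keeps $O(\log(dm/\eps))$ bits per stored function and per pass.
\end{theorem}
\end{graybox}

Thus $y$ is nearly optimal, and $H$ certifies this. The functions may encode linear, second-order cone or semidefinite constraints, and storing one costs only its description. When each function is described by an edge and $d=\Ot(n)$, the algorithm is semi-streaming.

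\begin{graybox}
\begin{theorem}\label{thm:dmon}
Let the edges of $G$ arrive in a stream. The following hold with high probability.
\begin{enumerate}
\item For $f:V\to[k]$ with $2\le k\le n$, one can compute $\dmon(f)$ exactly, a closest monotone function, and a subgraph with $\Ot(nk)$ edges on which $f$ has the same distance. This takes $O(\sqrt{nk}\log^2n)$ passes and $\Ot(nk)$ space. If the edges are split between two players, it takes $\Ot(nk)$ bits of communication in $O(\sqrt{nk}\log^2n)$ rounds.
\item Let $C:[0,1]^V\to[0,1]$ be convex and $1$-Lipschitz in $\ell_\infty$. One can find a monotone $g:V\to[0,1]$ that minimizes $C$ up to additive error $\eps$, in $O(\sqrt n\log n\log(n/\eps))$ passes and $\Ot(n)$ space.
\end{enumerate}
\end{theorem}
\end{graybox}

Part 2 includes the normalized $L_p$ distance to a given $f:V\to[0,1]$, for every $p\ge1$. Part 1 with $k=2$ includes exact bipartite matching, and the returned subgraph then contains a maximum matching.

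The factor $k$ in Part 1 is the price of the non-convexity of Hamming distance. It cannot be avoided.

\begin{graybox}
\begin{theorem}\label{thm:lb}
Let $1\le q\le n/4$. Suppose a $p$-pass algorithm with $S$ bits of space computes, with probability $2/3$, a $(1+\frac1{4q})$-approximation of $\dmon(f)$ for $f:V\to[2q+1]$. Then $pS=\Omega(nq/\log(n/q))$. The same bound holds for two-party communication, and it holds even when every path of $G$ has at most two edges.
\end{theorem}
\end{graybox}

Hence the communication complexity of the exact distance is $\widetilde\Theta(nk)$ for all $3\le k\le n$. For real-valued functions, $pS=\Omega(n^2)$, so a semi-streaming algorithm needs $\widetilde\Omega(n)$ passes.

\paragraph{What is not proved.} We do not prove that $\sqrt d$ passes are necessary, and for Boolean functions the exact algorithm remains slower than the approximation of \cite{HLMT}. Our upper bounds are also information-theoretic. The algorithm solves convex programs on the stored items exactly, and we charge neither the time nor the scratch space for doing so.

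\subsection{Main Technique: Inscribed Ellipsoids With Random Margins}

\paragraph{Following a path.} Consider the intersection of the epigraphs of the $h_i$. Among its inscribed ellipsoids, choose the one that maximizes log-volume minus $t$ times the height of the center. As $t$ grows, the center descends to the optimum. While $t$ doubles, the ellipsoid undergoes only about $\sqrt d$ small relative changes. If we hold every constraint that nearly touches the current ellipsoid, we can compute the next one without reading the stream. One pass then finds the constraints that nearly touch the new ellipsoid.

\paragraph{Too many constraints.} All $m$ constraints may nearly touch the ellipsoid. Even its exact contacts can number $\Theta(d^2)$. To thin them out, we give constraint $i$ a random radius $r_i\in[1,2]$ with an exponential tail, and require it to contain the ellipsoid \emph{dilated by $r_i$}. Constraints with large radii then shield the others.

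\paragraph{Counting by leaving one out.} John's optimality conditions distribute a total weight of $d+1$ among the constraints. Fix all radii except $r_i$. There is a threshold above which $r_i$ affects the ellipsoid, and we show that the weight of $i$ grows at least linearly beyond it. Since the tail is exponential, $r_i$ is about as likely to be just above the threshold as just below it. So the nearly touching constraints can be charged to the total weight. A dyadic version of this argument counts them along the whole path at once.

\subsection{Future Directions and Open Problems}

Can the exact Boolean distance be computed in $n^{1/2-\Omega(1)}$ passes with $\Ot(n)$ space? Theorem~\ref{thm:main} ignores the graph structure that \cite{HLMT} exploits for reachability. It would also be interesting to extend the method to non-bipartite matching, whose dual has exponentially many variables, and to give a time-efficient implementation.

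\subsection{Further Related Work}

\paragraph{Streaming optimization.} For general constraints, implementations of Clarkson's algorithm \cite{Cla,AKZ} and cutting-plane methods use a number of passes at least linear in $d$. For linear programs, Liu, Song, Zhang, Zhang and Zhou \cite{LSZ} use $\Ot(\sqrt d)$ passes and $\Ot(d^2)$ space, even if the constraints are sparse. For minimum-cost flow, van den Brand, Song and Weng \cite{BSW} use $\Ot(\sqrt n)$ passes and $\Ot(n^{3/2})$ space. Assadi et al.\ \cite{AJJ} gave the first semi-streaming algorithm for exact bipartite matching with $n^{1-\Omega(1)}$ passes. Blikstad et al.\ \cite{BBE} solved that problem with $\Ot(n)$ communication in $\Ot(n)$ rounds.

\paragraph{Borrowed ideas.} The optimality conditions are John's \cite{John}. Inscribed ellipsoids drive the cutting-plane method of Tarasov, Khachiyan and Erlikh \cite{TKE}, and they motivate the barrier of Lee and Sidford \cite{LS}. Our step count follows the analysis of adaptive cooling schedules \cite{SVV}. The random radii are inspired by exponential shifts \cite{MPX}, and the threshold argument by the isolation lemma \cite{MVV}. Dyadic accounting of changes along a central path appears in \cite{CLS}. The encoding of $k$ labels by thresholds is standard \cite{Ish}.

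\section{Preliminaries}

\subsection{Definitions and Notation}

Every pass presents the same items in the same order. The \emph{space} of an algorithm is the number of bits it keeps between consecutive items. The function $f$ is read and stored first. As in \cite{ABC}, an $\alpha$-approximation of $x$ is a value in $[x/\alpha,x]$.

Put $D=d+1$, and let $B$ be the unit ball of $\R^D$. The norm $\|\cdot\|$ is the Euclidean norm for vectors and the operator norm for matrices. Define the closed convex sets
\[
K_0=\cX\times[0,\infty),\qquad K_i=\{(y,s):y\in\cX,\ s\ge h_i(y)\}\quad(i\in[m]).
\]
Ellipsoids are full-dimensional. For an ellipsoid $\cE$, let $\cE(r)$ be its dilation by $r$ about its center. Its \emph{height} $s(\cE)$ is the last coordinate of its center.

\begin{definition}[Depth]
The depth $\rho_i(\cE)$ is the largest $r\in[0,3]$ with $\cE(r)\subseteq K_i$. It is $0$ if there is no such $r$.
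\end{definition}

In the \emph{coordinates of $\cE$}, meaning affine coordinates in which $\cE=B$, any ellipsoid is $\cE'=v+LB$ for a unique symmetric positive definite $L$. We set $\dist_\cE(\cE')=\max(\|v\|,\|L-I\|)$.

\subsection{Standard Facts}

\begin{fact}\label{fact:depth}
For every $i$, we have $|\rho_i(\cE)-\rho_i(\cE')|\le4\dist_\cE(\cE')$.
\end{fact}
\begin{proof}
Let $\alpha=\dist_\cE(\cE')$. The claim is trivial if $\alpha\ge3/4$. Otherwise, for $0\le r\le3$ we have $\cE'(r)\subseteq\cE(r+4\alpha)$, and also $\cE(r-4\alpha)\subseteq\cE'(r)$ when $r\ge4\alpha$.
\end{proof}

A pair $(u,v)$ is \emph{violated} if $u$ reaches $v$ and $f(u)>f(v)$.

\begin{fact}[see \cite{FLN}]\label{fact:cover}
$\dmon(f)$ is the least size of a vertex set that meets every violated pair. Some closest monotone function uses only values taken by $f$.
\end{fact}

For Boolean $q\times N$ matrices $X,Y$, let $\mathsf{Tribes}_{q,N}(X,Y)=\bigwedge_{i\le q}\bigvee_{j\le N}(X_{ij}\wedge Y_{ij})$.

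\begin{fact}[Jayram, Kumar and Sivakumar \cite{JKS}]\label{fact:tribes}
If Alice holds $X$ and Bob holds $Y$, the bounded-error randomized communication complexity of $\mathsf{Tribes}_{N,N}$ is $\Omega(N^2)$.
\end{fact}

\section{The Global Ellipsoid Path}\label{sec:global}

This section studies a path defined by all $m$ functions. Section~\ref{sec:stream} follows it in the stream.

Fix radii $r_1,\dots,r_m\in[1,2]$, and put $r_0=4$. An ellipsoid $\cE$ is \emph{$H$-feasible} if $\cE(r_i)\subseteq K_i$ for all $i\in H\cup\{0\}$. For $t>0$, let
\[
\Phi_t(\cE)=\ln\vol(\cE)-t\,s(\cE).
\]
Feasible ellipsoids exist, for example tiny balls at height $2$. Every feasible ellipsoid lies in $\cX\times[0,2s(\cE)]$. Hence the superlevel sets of $\Phi_t$ are compact, and $\Phi_t$ has an $H$-feasible maximizer.

\subsection{Optimality and Stability}

Fix $H$, $t$ and a maximizer $\cE$, and use the coordinates of $\cE$. For a fixed vector $\zeta$,
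\[
\Phi_t(v+LB)-\Phi_t(B)=\ln\det L-t\langle\zeta,v\rangle .
\]
A \emph{contact} is a pair $(i,a)$ with $i\in H\cup\{0\}$, $\|a\|=1$ and $K_i\subseteq\{z:\langle a,z\rangle\le r_i\}$.

\begin{lemma}[John's conditions]\label{lem:john}
There are finitely many contacts $(i_j,a_j)$ and weights $w_j>0$ with
\[
\sum_jw_ja_ja_j^\top=I,\qquad\sum_j\frac{w_j}{r_{i_j}}a_j=-t\zeta .
\]
\end{lemma}
\begin{proof}
Support functions are lower semicontinuous, so the vectors $(aa^\top,a/r_i)$ given by contacts form a compact set. Their matrix parts have trace $1$, so they generate a closed cone.

Suppose $(I,-t\zeta)$ is outside this cone. Separation gives a symmetric $S$ and a vector $v$ such that $\tr S-t\langle\zeta,v\rangle>0$, while $a^\top Sa+\langle a,v\rangle/r_i\le0$ at every contact. Subtracting a small multiple of $I$ from $S$ makes the latter inequalities strict.

For small $\lambda>0$, the ellipsoid $\lambda v+(I+\lambda S)B$ is then $H$-feasible. Indeed, in directions near a contact of $K_i$, the support function of its $r_i$-dilate is at most $r_i$. In the remaining directions, the support function of $K_i$ exceeds $r_i$ by a fixed amount. This ellipsoid has larger $\Phi_t$ than $B$, a contradiction.
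\end{proof}

Fix such contacts and weights. Taking traces gives $\sum_jw_j=D$. Call $W_i=\sum_{j:i_j=i}w_j$ the \emph{weight} of $i$.

For any ellipsoid $\cE'=v+LB$, define
\[
\sigma_j=1-\|La_j\|-\langle a_j,v\rangle/r_{i_j}.
\]
If $\cE'(r_{i_j})\subseteq K_{i_j}$, then $\sigma_j\ge0$. Let $\varphi(x)=x-1-\ln x\ge0$. Lemma~\ref{lem:john} and the bound $\|La_j\|\ge a_j^\top La_j$ give our main inequality:
\begin{equation}\label{eq:main}
\Phi_t(\cE)-\Phi_t(\cE')=-\ln\det L+\sum_jw_j\big(\sigma_j+\|La_j\|-1\big)\ \ge\ \tr\varphi(L)+\sum_jw_j\sigma_j .
\end{equation}

\begin{lemma}\label{lem:close}
If $\tr\varphi(L)+\sum_jw_j|\sigma_j|\le\eta\le1/4$, then $\dist_\cE(\cE')\le10\sqrt\eta$.
\end{lemma}
\begin{proof}
Since $\varphi(2)>1/4$, all eigenvalues of $L$ lie in $(0,2]$. On that interval $\varphi(x)\ge(x-1)^2/4$, so $\|L-I\|_F\le2\sqrt\eta$.

The definition of $\sigma_j$ gives $|\langle a_j,v\rangle|\le4(\|(L-I)a_j\|+|\sigma_j|)$. Using $\sum_jw_ja_ja_j^\top=I$ and Cauchy--Schwarz,
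\[
\|v\|^2=\sum_jw_j\langle a_j,v\rangle^2\le4\|v\|\,\|L-I\|_F+4\|v\|\sum_jw_j|\sigma_j|\le10\sqrt\eta\,\|v\|.\qedhere
\]
\end{proof}

\begin{lemma}[Stability]\label{lem:stable}
Let $\cE'$ be $H$-feasible, and let $\Delta=\Phi_t(\cE)-\Phi_t(\cE')$.
\begin{enumerate}
\item If $\Delta\le\eta\le1/4$, then $|\rho_i(\cE)-\rho_i(\cE')|\le40\sqrt\eta$ for all $i\in[m]$. If $\Delta=0$, then $\cE'=\cE$.
\item $\sum_{i\in H}W_i\,(\rho_i(\cE')-r_i)\le11\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
All $\sigma_j$ are nonnegative, so Part 1 follows from \eqref{eq:main}, Lemma~\ref{lem:close} and Fact~\ref{fact:depth}.

For Part 2, write the right side of \eqref{eq:main} as $\sum_jw_j(a_j^\top\varphi(L)a_j+\sigma_j)$, in which every term is nonnegative. Consider a contact with $i=i_j\ne0$, and let $x=\rho_i(\cE')-r_i\in[0,2]$. From $\langle a_j,v\rangle+\rho_i(\cE')\|La_j\|\le r_i$ we get $\sigma_j\ge x\|La_j\|/2$.

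If $\|La_j\|\ge1/2$, this is at least $x/4$. Otherwise $a_j^\top La_j<1/2$, and Jensen's inequality gives $a_j^\top\varphi(L)a_j\ge\varphi(1/2)>2/11\ge x/11$. Summing over the contacts proves Part 2.
\end{proof}

The maximizer is therefore unique. We denote it by $\cE^H_t$, and write $\cE_t=\cE_t^{[m]}$. Let $W_i(t)$ be the weight of $i$ at $\cE_t$, for an arbitrary fixed choice of contacts and weights.

\begin{lemma}[Locality]\label{lem:local}
If $\rho_i(\cE_t)>r_i$ for all $i\in[m]\setminus H$, then $\cE_t=\cE_t^H$.
\end{lemma}
\begin{proof}
No such $i$ has a contact with $\cE_t$. Hence the right side of \eqref{eq:main} is nonnegative for every $H$-feasible $\cE'$.
\end{proof}

\begin{lemma}[Leaving one out]\label{lem:loo}
Let $\cE^-=\cE_t^{[m]\setminus\{i\}}$ and $\theta=\rho_i(\cE^-)$. If $r_i\le\theta$, then $\cE_t=\cE^-$. Otherwise $W_i(t)\ge(r_i-\theta)/1600$.
\end{lemma}
\begin{proof}
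In the first case $\cE^-$ is $[m]$-feasible, so it equals $\cE_t$.

In the second case put $\beta=(r_i-\theta)/4\le1/2$, and write $\cE^-=v^-+L^-B$ in the coordinates of $\cE_t$. By Fact~\ref{fact:depth}, $\dist_{\cE_t}(\cE^-)\ge\beta$. Choose $\lambda\in(0,1]$ so that
\[
\cE'=\lambda v^-+((1-\lambda)I+\lambda L^-)B
\]
is at distance exactly $\beta$ from $\cE_t$. By convexity, $\cE'$ satisfies every constraint except possibly $i$. By concavity of $\ln\det$, we have $\Phi_t(\cE')\ge\Phi_t(\cE_t)$.

Only contacts of $i$ can have $\sigma_j<0$, and these have $|\sigma_j|\le2\beta$. Thus \eqref{eq:main}, applied to $\cE'$, gives
\[
\tr\varphi(L)+\sum_jw_j|\sigma_j|\le4\beta W_i(t).
\]
If the right side exceeds $1/4$, then $W_i(t)>1/8$. If not, Lemma~\ref{lem:close} gives $\beta\le10\sqrt{4\beta W_i(t)}$. In both cases $W_i(t)\ge\beta/400$.
\end{proof}

\begin{lemma}[The path]\label{lem:path}
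For every $H\subseteq[m]$:
\begin{enumerate}
\item $\opt(H)\le s(\cE^H_t)\le\opt(H)+D/t$.
\item For $t<t'$, the nonnegative numbers $\Phi_t(\cE_t^H)-\Phi_t(\cE_{t'}^H)$ and $\Phi_{t'}(\cE_{t'}^H)-\Phi_{t'}(\cE_t^H)$ sum to $(t'-t)\big(s(\cE_t^H)-s(\cE_{t'}^H)\big)$. In particular, the height is nonincreasing in $t$.
\item $\cE^H_{1/4}=\cE^\emptyset_{1/4}$, and this ellipsoid has depth $3$ in every $K_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The center lies in $K_i$ for all $i\in H\cup\{0\}$, which gives the lower bound. For the upper bound, let $y^*$ attain $\opt(H)$. Contract $\cE_t^H$ toward $(y^*,\opt(H))$ by a factor $\lambda<1$. This preserves feasibility and changes $\Phi_t$ by $D\ln\lambda+t(1-\lambda)(s(\cE_t^H)-\opt(H))$. The change is at most $0$; now let $\lambda\to1$.

(2) Expand the definition of $\Phi$.

(3) Scaling the last coordinate by $\lambda>0$ preserves $K_0$ and changes $\Phi_t(\cE)$ by $\ln\lambda-t(\lambda-1)s(\cE)$. So $\cE^\emptyset_t$ has height $1/t$, which is $4$ at $t=1/4$. Its $4$-dilate lies in $K_0$. Hence its $3$-dilate lies in $\cX\times[1,\infty)$, which is contained in every $K_i$.
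\end{proof}

\subsection{Few Constraints Come Near the Path}

We use the parameters
\begin{gather*}
b=\lceil2\ln m\rceil+2,\qquad\delta=1/b,\qquad\eta=(\delta/80)^2,\\
J=\lceil\log_2(4D/\eps)\rceil,\qquad Q=\lceil\log_2(D/\eta)\rceil,\qquad\ell=J+Q,\qquad\gamma=1/(4b\ell).
\end{gather*}
The \emph{phases} are the $J$ intervals $[a,2a]$ with $a=2^j/4$ and $0\le j<J$. Divide each phase into $2^Q$ equal steps, and let $\cT$ be the resulting grid. By Lemma~\ref{lem:path}, the height of $\cE_t^H$ drops by at most $D/a$ during the phase $[a,2a]$.

Draw the radii independently from $\{1,1+\gamma,\dots,2\}$, with $\Pr[r_i=x]=e^{-bx}/Z$, where $Z$ is the normalizing constant. Call $i$ \emph{near} if $\rho_i(\cE_t)\le r_i+\delta$ for some $t\in\cT$.

\begin{lemma}\label{lem:count}
The expected number of near indices is $O(DJb^2\ell^3)$.
\end{lemma}
\begin{proof}
\textbf{A budget.} For each phase and each $0\le j\le Q$, divide the phase into $2^j$ equal intervals. Let $\mathcal P$ be the set of endpoint pairs $(t^-,t^+)$ of all these intervals. Define
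\[
Y_i=\sum_{(t^-,t^+)\in\mathcal P}W_i(t^+)\,\big(\rho_i(\cE_{t^-})-r_i\big),
\]
a sum of nonnegative terms. Apply Lemma~\ref{lem:stable}(2) at $t^+$, followed by Lemma~\ref{lem:path}(2). In the phase $[a,2a]$, the intervals of level $j$ contribute at most $11\cdot a2^{-j}\cdot D/a$ to $\sum_iY_i$. Hence, for every choice of radii,
\begin{equation}\label{eq:budget}
\sum_iY_i\le22DJ .
\end{equation}

\textbf{One index.} Fix $i$ and condition on the other radii. The function $\theta(t)=\rho_i(\cE_t^{[m]\setminus\{i\}})$ does not depend on $r_i$. Let $t^*$ minimize it on $\cT$, and let $x$ be $\max(1,\theta(t^*))$ rounded up to a multiple of $\gamma$.

If $r_i<\theta(t^*)-\delta$, then Lemma~\ref{lem:loo} gives $\rho_i(\cE_t)=\theta(t)>r_i+\delta$ for all $t\in\cT$. So a near index has $r_i\ge x-2\delta$. Summing a geometric series, and using $1-e^{-b\gamma}\ge1/(8\ell)$,
\begin{equation}\label{eq:near}
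\Pr[i\text{ is near}]\le8e^2\ell\,e^{-bx}/Z .
\end{equation}
If $x>3/2$, this is at most $8e^2\ell/m$, because $Z\ge e^{-b}$ and $e^{-b/2}\le1/m$.

Now suppose $x\le3/2$. There is a chain $t^*=\tau_0>\tau_1>\dots>\tau_c=1/4$ with $c\le\ell$ and $(\tau_j,\tau_{j-1})\in\mathcal P$ for all $j$. It uses the binary expansion of $t^*$ within its phase, and then whole phases. We have $\theta(\tau_0)\le x$, while $\theta(\tau_c)=3$ by Lemma~\ref{lem:path}(3). Since $2\ell\gamma\le1/4$, there is a least $j\ge1$ with $\theta(\tau_j)\ge x+2j\gamma$. It satisfies $\theta(\tau_{j-1})\le x+2(j-1)\gamma$.

Put $x'=x+(2j-1)\gamma\le2$. When $r_i=x'$, Lemma~\ref{lem:loo} gives both
\[
W_i(\tau_{j-1})\ge\gamma/1600\qquad\text{and}\qquad\rho_i(\cE_{\tau_j})-r_i=\theta(\tau_j)-x'\ge\gamma .
\]
Then $Y_i\ge\gamma^2/1600$. Moreover $\Pr[r_i=x']\ge e^{-1/2}e^{-bx}/Z$, since $b(x'-x)\le1/2$. Comparing with \eqref{eq:near}, we obtain $\Pr[i\text{ is near}]=O(\ell\gamma^{-2})\,\mathbb E[Y_i]$.

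In both cases, $\Pr[i\text{ is near}]\le O(\ell/m)+O(\ell\gamma^{-2})\,\mathbb E[Y_i]$. Remove the conditioning, sum over $i$, and apply \eqref{eq:budget}.
\end{proof}

\section{Implementation in the Stream}\label{sec:stream}

We first assume that the radius $r_i$ is attached to the $i$-th item. Section~\ref{sec:random} removes this assumption.

\begin{tcolorbox}[colback=white,colframe=black,arc=0pt,boxrule=1pt]
\textbf{Algorithm 1:} \textsc{FollowEllipsoid}

\smallskip
Start with $H=\emptyset$ and $t=1/4$. While $t<2^J/4$, repeat the following.
\begin{enumerate}
\item Let $[a,2a]$ be the phase with $a\le t<2a$. Let $t'$ be the largest point of $\cT\cap(t,2a]$ with
\[
(t'-t)\big(s(\cE_t^H)-s(\cE_{t'}^H)\big)\le\eta .
\]
\item Set $t\gets t'$ and $\cE\gets\cE_t^H$.
\item In one pass, add to $H$ every $i\notin H$ with $\rho_i(\cE)\le r_i+\delta$, storing $h_i$ and $r_i$.
\end{enumerate}
Return $H$ and the first $d$ coordinates $y$ of the center of $\cE_t^H$.
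\end{tcolorbox}

The point $t'$ exists. Indeed, for the grid point following $t$, the product in Step 1 is at most $a2^{-Q}\cdot D/a\le\eta$.

\subsection{Validity}

\begin{lemma}\label{lem:inv}
Initially and after every iteration, $\cE_t^H=\cE_t$, and $\rho_i(\cE_t)>r_i+\delta$ for all $i\notin H$. Every index in $H$ is near.
\end{lemma}
\begin{proof}
The initial claim is Lemma~\ref{lem:path}(3). Assume the claim holds before an iteration.

By Step 1 and Lemma~\ref{lem:path}(2), we have $\Phi_t(\cE_t^H)-\Phi_t(\cE_{t'}^H)\le\eta$. By Lemma~\ref{lem:stable}(1), every depth changes by at most $40\sqrt\eta=\delta/2$ between these two ellipsoids. Hence $\cE_{t'}^H$ also satisfies the constraints outside $H$, and so it equals $\cE_{t'}$.

It remains the maximizer when $H$ grows. Step 3 restores the margin for the indices outside $H$, and it adds only near indices.
\end{proof}

\subsection{Pass Complexity}

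\begin{lemma}\label{lem:passes}
Each phase takes at most $2\sqrt{D/\eta}+1$ passes.
\end{lemma}
\begin{proof}
Consider an iteration that moves from $t$ to $t'<2a$, and let $t''$ be the grid point after $t'$. We claim that
\[
(t''-t)\big(s(\cE_t)-s(\cE_{t''})\big)>\eta .
\]
Suppose not. Lemmas~\ref{lem:path}(2) and~\ref{lem:stable}(1), applied with $[m]$, show that the depths of $\cE_t$ and $\cE_{t''}$ differ by at most $\delta/2$. By Lemmas~\ref{lem:inv} and~\ref{lem:local}, $\cE_{t''}=\cE_{t''}^H$ for the set $H$ at the start of the iteration. Then $t''$ satisfies the condition of Step 1, contradicting the choice of $t'$.

The intervals $[t,t'']$ cover each grid step at most twice. So their lengths sum to at most $2a$, and their height drops sum to at most $2D/a$. If there are $M$ such intervals, Cauchy--Schwarz gives $M\sqrt\eta\le\sqrt{2a\cdot2D/a}=2\sqrt D$. One further iteration ends the phase.
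\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:random}

At termination $t\ge D/\eps$. The center $(y,s)$ of $\cE_t^H=\cE_t$ lies in every $K_i$. By Lemma~\ref{lem:path}(1),
\[
\max_{i\in[m]}h_i(y)\le s\le\opt(H)+\eps .
\]
Lemma~\ref{lem:passes} gives $O(Jb\sqrt D)$ passes. Lemmas~\ref{lem:count} and~\ref{lem:inv} give $\mathbb E|H|=O(DJb^2\ell^3)$. These are the stated bounds.

It remains to avoid storing the ellipsoids and the $m$ radii. The algorithm keeps only a \emph{transcript}. This lists the value of $t$ in each pass and, for each stored function, its index, its radius and the pass that added it. Every ellipsoid used so far is determined by the transcript and the stored functions, and is recomputed when needed.

For $i\notin H$, let $u_i$ be the minimum of $\rho_i(\cE)-\delta$ over the ellipsoids $\cE$ of the completed passes, or $\infty$ if there are none. The radius vectors that produce a given transcript form a product set: each stored radius has its recorded value, and each other radius satisfies $r_i<u_i$. Given the transcript, the unstored radii are therefore independent, and each has its original law conditioned on $r_i<u_i$.

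When an unstored $h_i$ arrives, we draw a fresh radius from this conditional law and apply the test of Step 3. We forget the radius if the test fails. By induction on the passes, the transcript has the same distribution as before. \qed

\section{Streaming Distance-to-Monotonicity Computation}

We first turn the approximate guarantee of Theorem~\ref{thm:main} into exact feasibility for order constraints.

\begin{lemma}\label{lem:order}
Let $C:[0,1]^N\to[0,1]$ be convex and $1$-Lipschitz in $\ell_\infty$. Suppose each of $m$ stream items is a list of inequalities of the form $x_a\le x_{a'}$. With one call to Theorem~\ref{thm:main}, in dimension $N$ and with accuracy $\eps/(N+1)$, and one more pass, we obtain a point $\bar x$ that satisfies all items and has
\[
C(\bar x)\le\min\{C(x):x\text{ satisfies the items in }H\}+\eps .
\]
\end{lemma}
\begin{proof}
Let $\nu_i(x)$ be the largest value of $\max(0,x_a-x_{a'})$ over the inequalities of item $i$. Apply the theorem to $h_i=(C+N\nu_i)/(N+1)$ on $[0,1]^N$, and let $x$ be its output. The extra pass finds an item attaining $\nu=\max_i\nu_i(x)$. If $C_H$ denotes the minimum in the statement, then
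\[
C(x)+N\nu\le(N+1)\opt(H)+\eps\le C_H+\eps .
\]
Sort the coordinates of $x$, and cut the sorted list wherever two consecutive values differ by more than $\nu$. Form $\bar x$ by replacing each value with the least value of its group.

Then $\|\bar x-x\|_\infty\le N\nu$, so $C(\bar x)\le C_H+\eps$. Also, $x_a\le x_{a'}+\nu$ implies $\bar x_a\le\bar x_{a'}$. Hence $\bar x$ satisfies every item.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dmon}]
To bound the space with high probability, run $O(\log n)$ copies in parallel, and abandon any copy whose set $H$ exceeds twice the bound on its expected size. Every surviving copy is correct.

Part 2 is Lemma~\ref{lem:order}, with the item $x_u\le x_v$ for each edge $(u,v)$.

For Part 1, use variables $x_{v,j}$ for $v\in V$ and $2\le j\le k$, together with the constants $x_{v,1}=1$ and $x_{v,k+1}=0$. An edge $(u,v)$ is the item $\{x_{u,j}\le x_{v,j}:2\le j\le k\}$, which is stored as a single edge. In each pass we also generate, for every vertex $v$, the item $\{x_{v,j+1}\le x_{v,j}:2\le j<k\}$. Let
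\[
\mathrm{cost}(x)=\sum_{v\in V}\big(1-x_{v,f(v)}+x_{v,f(v)+1}\big),
\]
and apply Lemma~\ref{lem:order} with $C=\mathrm{cost}/(2n)$ and $\eps=1/(4n)$.

Let $d_H$ be the distance of $f$ to monotonicity on the subgraph of stored edges. By Fact~\ref{fact:cover}, it is attained by some $g:V\to[k]$. The point $x_{v,j}=\mathbf 1[g(v)\ge j]$ satisfies the items in $H$ and has cost $d_H$. So $\mathrm{cost}(\bar x)\le d_H+1/2$.

For $\lambda\in(0,1)$, put $g_\lambda(v)=\max\{j:\bar x_{v,j}>\lambda\}$. Each $g_\lambda$ is monotone on all of $G$. For uniform $\lambda$, the expected Hamming distance between $g_\lambda$ and $f$ is $\mathrm{cost}(\bar x)$. By integrality, the best $g_\lambda$ is at distance at most $d_H$ from $f$. Since $d_H\le\dmon(f)$, this function is optimal and $d_H=\dmon(f)$.

The dimension is $n(k-1)$ and $m=O(n^2)$, which gives the pass and space bounds. The memory is append-only. So two players, after exchanging $f$, can simulate each pass by sending only the new entries. Their total communication is $\Ot(nk)$.
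\end{proof}

To obtain bipartite matching, direct all edges from left to right, and give the left side the larger of two values. The violated pairs are exactly the edges. By Fact~\ref{fact:cover} and K\H{o}nig's theorem, $\dmon(f)$ is the maximum matching size, both in $G$ and in the stored subgraph.

\section{The Lower Bound}

We choose the values of $f$ so that the distance is large only if each of $q$ prescribed pairs of vertex groups is connected by a path.

\begin{lemma}\label{lem:rect}
For $1\le q\le N$, the randomized communication complexity of $\mathsf{Tribes}_{q,N}$ is $\Omega(qN/\log(2N/q))$.
\end{lemma}
\begin{proof}
Split an instance of $\mathsf{Tribes}_{N,N}$ into $\lceil N/q\rceil$ blocks of $q$ rows, padding with all-ones rows. Solve each block by majority over $O(\log(2N/q))$ runs, and output the AND of the answers. Now apply Fact~\ref{fact:tribes}.
\end{proof}

Let $N=\lfloor n/4\rfloor$ and $c=\lfloor N/q\rfloor$. Given $(X,Y)$, create the following vertices, and add isolated vertices to reach a total of $n$.
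\begin{itemize}
\item For each $i\in[q]$, a set $U_i$ of $c$ vertices with value $2i$, and a set $T_i$ of $c$ vertices with value $2i-1$.
\item For each $j\in[N]$, a vertex $z_j$ with value $2q+1$, a vertex $z'_j$ with value $2q$, and the edge $(z_j,z'_j)$.
\end{itemize}
Alice adds all edges from $U_i$ to $z_j$ when $X_{ij}=1$. Bob adds all edges from $z_j$ to $T_i$ when $Y_{ij}=1$. Every path has at most two edges. The set $U_i$ reaches $T_i$ exactly when the $i$-th rows of $X$ and $Y$ intersect.

\begin{lemma}\label{lem:yes}
If $\mathsf{Tribes}_{q,N}(X,Y)=1$, then $\dmon(f)\ge N+qc$.
\end{lemma}
\begin{proof}
Take the $N$ pairs $(z_j,z'_j)$ and, for each $i$, a perfect matching between $U_i$ and $T_i$. These are $N+qc$ disjoint violated pairs.
\end{proof}

\begin{lemma}\label{lem:no}
If $\mathsf{Tribes}_{q,N}(X,Y)=0$, then $\dmon(f)\le N+qc-c$.
\end{lemma}
\begin{proof}
Suppose the $i$-th rows are disjoint. Take all the $z_j$, the sets $U_a$ with $a>i$, and the sets $T_{a'}$ with $a'<i$. These are $N+(q-1)c$ vertices.

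A violated pair that avoids every $z_j$ cannot end at a vertex $z'_j$, because all values in the sets $U_a$ are at most $2q$. So it goes from some $U_a$ to some $T_{a'}$, with $a'\le a$. If it avoids our set, then $a\le i\le a'$, and therefore $a=a'=i$. But $U_i$ does not reach $T_i$. Hence our set meets every violated pair, and Fact~\ref{fact:cover} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Since $qc\le N$ and $c\ge N/(2q)$,
\[
\frac{N+qc}{N+qc-c}>1+\frac c{2N}\ge1+\frac1{4q}.
\]
By Lemmas~\ref{lem:yes} and~\ref{lem:no}, a $(1+\frac1{4q})$-approximation decides $\mathsf{Tribes}_{q,N}$. Lemma~\ref{lem:rect} gives the communication bound. A $p$-pass algorithm with $S$ bits of space yields a protocol with $O(pS)$ bits, which gives the streaming bound.
\end{proof}

\end{document}
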